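\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\f}{\boldsymbol f}
\newcommand{\g}{\boldsymbol g}
\newcommand{\X}{\boldsymbol X}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
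\newcommand{\val}{\operatorname{val}_z}
\newcommand{\conv}{\operatorname{conv}}

\title[Optimal exponents for values of $M$-functions]
{Optimal exponents in algebraic independence measures for values of $M$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adamczewski and Faverjon proved a Liouville-type inequality for polynomials in
the values of Mahler $M$-functions at an algebraic point $\alpha$, with an
exponent that depends on $\alpha$ in an unspecified way. We bound the best
exponent in terms of the one given by Dirichlet's box principle, with a constant
that does not depend on $\alpha$. We show that the two are equal, in every
degree, as soon as $\log(1/|\alpha|)$ is small compared with the height of
$\alpha$. For a Mahler system over $\mathbb Q$, we give an exact formula for the
best exponent at every regular rational point.
\end{abstract}

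\maketitle

\section{Introduction}\label{sec:intro}

An algebraic independence measure bounds a non-zero value
$|P(\xi_1,\ldots,\xi_r)|$ from below in terms of the degree and the height $H(P)$
of the polynomial $P$. In fixed degree, the quality of such a bound is measured by
the exponent of $H(P)$. The box principle shows that this exponent cannot go below
a certain value, and one would like to know whether that value is the true one. We
study this question for values of Mahler $M$-functions, whose definition is
recalled in Section~\ref{sec:def}. Our starting point is Case~(M$_q$) of the main
theorems of Adamczewski and Faverjon \cite{AF25}, in the form given in
\cite{AF26}.

\begin{thmletter}\label{thm:AF}
Let $f_1,\ldots,f_r$ be $M_q$-functions, well-defined at a point $\alpha\in\Qb$
with $0<|\alpha|<1$. Let $\tau$ be the transcendence degree over $\Qb(z)$ of the
functions $f_i(z^{q^j})$, $1\le i\le r$, $j\geq0$. There is a number $c$,
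depending on the functions and on $\alpha$, such that every
$P\in\mathbb Z[X_1,\ldots,X_r]$ of degree $d$ that does not vanish at
$\bxi=(f_1(\alpha),\ldots,f_r(\alpha))$ satisfies
\[
|P(\bxi)|\geq e^{-cd^{2\tau+2}}H(P)^{-cd^{\tau}}\,.
\]
\end{thmletter}

This theorem does not say how the exponent varies with $\alpha$, nor how far it is
from the truth. We need some notation to state our answers.

Let $\K\subset\mathbb C$ be a number field, $\cO_\K$ its ring of integers and
$\K_\infty\in\{\R,\mathbb C\}$ its closure. The height of a polynomial over
$\cO_\K$ is the largest modulus of the conjugates of its coefficients. For
$\bxi\in\mathbb C^r$, let $\omega_d(\bxi,\K)$ be the infimum of the
$\omega\geq0$ for which there is $c>0$ such that every
$P\in\cO_\K[X_1,\ldots,X_r]$ of degree at most $d$ satisfies
\begin{equation}\label{eq:alt}
\text{either}\quad P(\bxi)=0\qquad\text{or}\qquad |P(\bxi)|\geq c\,H(P)^{-\omega}\,.
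\end{equation}
Let $\Phi(d)$ be the dimension of the $\Qb$-vector space spanned by the monomials
of degree at most $d$ in $\bxi$, and set $\delta:=[\K:\mathbb Q]/[\K_\infty:\R]$.
The box principle gives
\begin{equation}\label{eq:dirichlet}
\omega_d(\bxi,\K)+1\geq\delta\,\Phi(d)\qquad\text{if }\bxi\in\K_\infty^r\,.
\end{equation}

We call $\K$ a \emph{field of definition} of $\bxi$ if the ideal of algebraic
relations of $\bxi$ over $\Qb$ has generators with coefficients in $\K$. Such
fields always exist, and $\mathbb Q$ is one if the $\xi_i$ are algebraically
independent. For values of $M_q$-functions at $\alpha$, any number field
containing $\alpha$ and the coefficients of the functions is a field of definition
\cite[Thm.\ 1.7]{AF17}.

Finally, let $h$ be the absolute logarithmic Weil height, and set
\[
\theta(\alpha):=\frac{\log(1/|\alpha|)}{h(\alpha)}\,,\qquad
\theta^*:=\min\{\theta(\alpha),2\delta\}\,.
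\]
For a reduced fraction $a/b$, we have $\theta(a/b)=1-\log|a|/\log b$.

Our first result applies to arbitrary $M_q$-functions and arbitrary points.

\begin{thm}\label{thm:general}
Let $f_1,\ldots,f_r$ be $M_q$-functions. There is a number $C>0$, depending only
on these functions, with the following property. Let $\alpha\in\Qb$,
$0<|\alpha|<1$, be a point at which they are well-defined, and let $\K$ be a field
of definition of $\bxi=(f_1(\alpha),\ldots,f_r(\alpha))$. Then
\[
\omega_d(\bxi,\K)+1\leq\max\{\delta,\,C\theta^*\}\,\Phi(d)
\qquad\text{for all }d\geq1\,.
\]
In particular, if $\theta(\alpha)\leq\delta/C$ and $\bxi\in\K_\infty^r$, then
\[
\omega_d(\bxi,\K)=\delta\,\Phi(d)-1\qquad\text{for all }d\geq1\,.
\]
\end{thm}

For functions related by a Mahler system, the second term of the maximum can be
identified. Let $\mu_d$ be the infimum of the $\mu$ such that
\[
\val Q(z,f_1(z),\ldots,f_r(z))\leq\mu\deg_zQ+O(1)
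\]
for all $Q\in\Qb[z,\X]$ of degree at most $d$ in $\X$ for which the left-hand side
is finite. This number depends on the functions alone. It is finite by Nishioka's
multiplicity estimate \cite[Thm.\ 4.3]{Ni96}.

\begin{thm}\label{thm:system}
Let $f_1,\ldots,f_r\in\Qb[[z]]$ be related by a Mahler system, and let
$\alpha\in\Qb$, $0<|\alpha|<1$, be a regular point. Let $\K$ be a field of
definition of $\bxi=(f_1(\alpha),\ldots,f_r(\alpha))$. Then, for all $d\geq1$,
\[
\omega_d(\bxi,\K)+1\leq\max\{\delta\,\Phi(d),\,\theta^*\mu_d\}\,.
\]
If $\K$ contains $\alpha$ and the coefficients of the functions and of the system,
then
\[
\omega_d(\bxi,\K)+1=\max\{\delta\,\Phi(d),\,\theta(\alpha)\mu_d\}\,.
\]
\end{thm}

For a single transcendental number $\xi$, the quantity $\omega_d(\xi,\mathbb Q)$
is Mahler's exponent $w_d(\xi)$, and $\Phi(d)=d+1$. Theorem~\ref{thm:general}
therefore contains the following statement.

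\begin{coro}\label{coro:wd}
For every $M$-function $f$, there is a number $C_f$ such that the following holds
whenever $\alpha\in\Qb$, $0<|\alpha|<1$, and $f(\alpha)$ is transcendental.
\begin{itemize}
\item[\rm(i)] We have $w_d(f(\alpha))\leq C_f\,d$ for all $d\geq1$.
\item[\rm(ii)] If $f(\alpha)$ is real and $h(\alpha)\geq C_f\log(1/|\alpha|)$,
then $w_d(f(\alpha))=d$ for all $d\geq1$.
\end{itemize}
\end{coro}

\begin{rem}
We add some comments on the scope of these results.
\begin{itemize}
\item By Northcott's theorem, the height condition in (ii) excludes only finitely
many points of bounded degree in any annulus $\eps\leq|\alpha|<1$. It cannot be
dropped. For $q\geq3$, Theorem~\ref{thm:system} shows that the irrationality
exponent of $\sum_{n}(a/b)^{q^n}$ is exactly $\max\{2,q\,\theta(a/b)\}$.

\item The constants are small in concrete cases. For instance, the numbers
$\sum_n(3/4)^{2^n}$ and $\prod_n(1-(3/4)^{2^n})$ satisfy $w_d=d$ for every $d$.
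These examples are treated in Section~\ref{sec:examples}.

\item Part (i) implies that transcendental values of $M$-functions are
$S$-numbers, as predicted in \cite[Conj.\ 5.1]{AF26}. It is more precise, since
the bound is the same at all algebraic points, whatever their degree.

\item Our proofs use the Subspace Theorem, so the constant $c$ in \eqref{eq:alt}
is ineffective. We improve the exponent of $H(P)$ in Theorem~\ref{thm:AF}, and not
the factor in front of it. We prove nothing about $E$-functions.
\end{itemize}
\end{rem}

\subsection{Organization of the paper}
Section~\ref{sec:def} fixes the terminology. In Section~\ref{sec:subspace}, we
extend the Subspace Theorem to modules over a ring of power sums. In
Section~\ref{sec:orbits}, we attach a ring of sequences to a Mahler system.
Section~\ref{sec:transfer} shows that a multiplicity estimate over this ring gives
a sharp linear independence measure, and Section~\ref{sec:mult} proves such an
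estimate. The two theorems are deduced in Section~\ref{sec:proofs}. Earlier work
and the sources of our arguments are discussed in Section~\ref{sec:history}.

\section{Main definitions}\label{sec:def}

\subsection{$M$-functions}
Let $q\geq2$ be an integer. Power series $g_1,\ldots,g_m$ in $\Qb[[z]]$ are
\emph{related by a Mahler system} if their column vector satisfies
\begin{equation}\label{eq:system}
\g(z)=A(z)\g(z^q)\,,\qquad A\in\mathrm{GL}_m(\Qb(z))\,.
\end{equation}
An \emph{$M_q$-function} is a coordinate of such a vector, and an $M$-function is
an $M_q$-function for some $q$. Any finite set of $M_q$-functions occurs in a
common system. These series converge near $0$, extend meromorphically to the open
unit disk, and have their coefficients in a number field. A point $\alpha$ is
\emph{regular} if $A$ is defined and invertible at all the points
$\alpha_k:=\alpha^{q^k}$, $k\geq0$. We set
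\[
A_k(z):=A(z)A(z^q)\cdots A(z^{q^{k-1}})\,,\qquad\text{so that}\quad
\g(z)=A_k(z)\g(z^{q^k})\,.
\]

\subsection{Hilbert functions}
Take $p$ elements in a commutative algebra over a field. Let $\varphi(D)$ be the
dimension of the space spanned by their monomials of degree at most $D$. Then
\begin{equation}\label{eq:hilbert}
\varphi(D')\geq(D'/D)^p\varphi(D)\qquad(1\leq D'\leq D)\,.
\end{equation}
Indeed, homogenize the standard monomials of degree at most $D$ for a degree
ordering. This gives a set $\mathcal M_D\subset\mathbb N^{p+1}$ of $\varphi(D)$
vectors with coordinate sum $D$. Lowering a positive coordinate of an element of
$\mathcal M_{D+1}$ by one gives an element of $\mathcal M_D$. Summing coordinates,
we get $(D+1)\varphi(D+1)\leq(D+1+p)\varphi(D)$, which implies
\eqref{eq:hilbert}.

\subsection{Normed spaces}
We write norms logarithmically. Let $\lambda$ be the logarithm of an ultrametric
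absolute value on a field. A \emph{norm} on a finite-dimensional space $V$ is a
function of the form
\[
\Big\|\sum_j t_jx_j\Big\|=\max_j\big(\lambda(t_j)+\|x_j\|\big)\,,
\qquad\|x_j\|\in\R\,,
\]
for some basis $(x_j)$. Any such basis is called \emph{orthogonal}. We use three
standard facts, which follow from Gaussian elimination.
\begin{itemize}
\item Every flag of subspaces has an adapted orthogonal basis. In particular,
subspaces and quotients inherit norms.
\item (Hadamard's inequality.) If $\Delta$ is a non-zero alternating form of top
degree, then $\sum_j\|x_j\|-\lambda(\Delta(x_1,\ldots,x_n))$ takes its minimum at
every orthogonal basis.
\item Suppose that $\lambda$ is trivial. Then every real-valued ultrametric
function on $V\setminus\{0\}$ that is invariant under scalars is a norm. The
minimum of $\sum_j\|x_j\|$ over all bases is denoted by $\deg(V,\|\cdot\|)$. It
increases with the norm, and $\deg V=\deg V'+\deg V/V'$ for every subspace $V'$.
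\end{itemize}

\section{A Subspace Theorem over rings of power sums}\label{sec:subspace}

Let $\LL$ be a number field and $S$ a finite set of places containing the
Archimedean ones. The absolute values $|\cdot|_v$ extend the usual ones of
$\mathbb Q$, and $n_v:=[\LL_v:\mathbb Q_v]/[\LL:\mathbb Q]$. Unless otherwise
stated, $v$ runs over $S$.

\subsection{A field of sequences}
Fix integers $k_i\to\infty$ and a non-principal ultrafilter $\cU$ on the indices
$i$. Let $\Omega$ be the set of sequences $(x_i)$ in $\LL$ with
$h(x_i)=O(q^{k_i})$, two sequences being identified when they agree on a member of
$\cU$. This is a field containing $\LL$. For $v\in S$, the formula
\[
\lambda_v(x):=\lim_{\cU}q^{-k_i}\log|x_i|_v
\]
defines the logarithm of an ultrametric absolute value on $\Omega$, trivial on
$\LL$. Let $\cO\subset\Omega$ be the $\LL$-algebra spanned by the sequences of
$S$-integers.

\begin{lem}\label{lem:schmidt}
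Every finite-dimensional $\LL$-subspace $V\subset\cO$ satisfies
\[
\sum_vn_v\deg(V,\lambda_v)\geq0\,.
\]
\end{lem}

\begin{proof}
In dimension $n=1$, this follows from the product formula. Let $n\geq2$, and
represent a basis of $V$ by a sequence of $S$-integral vectors
$\boldsymbol x_i\in\LL^n$. Suppose that the sum is negative. Then there are
$\eps>0$ and, for each $v$, independent linear forms $L_{v,1},\ldots,L_{v,n}$ over
$\LL$, such that
\[
\sum_vn_v\sum_j\log|L_{v,j}(\boldsymbol x_i)|_v<-\eps\,h(\boldsymbol x_i)
\]
for all $i$ in a member of $\cU$. The Subspace Theorem of Schmidt and Schlickewei
\cite[Cor.\ 7.2.5]{BG} states that the $S$-integral solutions of this inequality
lie in finitely many hyperplanes. One of them contains $\boldsymbol x_i$ for all
$i$ in a member of $\cU$. This is a linear relation in our basis, a contradiction.
\end{proof}

Let $G$ be a torsion-free group of $S$-units, and let $\Gamma\subset\cO^\times$ be
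the group of the sequences $(s^{q^{k_i}})_i$, $s\in G$. For such an element
$\gamma$, we have $\lambda_v(\gamma)=\log|s|_v$, and hence
$\sum_vn_v\lambda_v(\gamma)=0$.

\begin{lem}\label{lem:gauss}
The elements of $\Gamma$ are linearly independent over $\LL$, and
$\lambda_v(\sum c_\gamma\gamma)=\max\{\lambda_v(\gamma):c_\gamma\neq0\}$ for all
$c_\gamma\in\LL$.
\end{lem}

\begin{proof}
Let $x=\sum c_j\gamma_j$, where the $\gamma_j$ are linearly independent and
$c_1\neq0$. Apply Lemma~\ref{lem:schmidt} to their span, using the basis
$(x,\gamma_2,\ldots)$ at $v$ and the basis $(\gamma_j)$ elsewhere. This gives
$\lambda_v(x)\geq\lambda_v(\gamma_1)$. If moreover $x\in\Gamma$, the product
formula forces equality for all $v$, so $x=\gamma_1$ by Kronecker's theorem. Both
claims follow.
\end{proof}

Thus $R:=\LL[\Gamma]$ is a ring of Laurent polynomials, and in particular a unique
factorization domain. Let $\F\subset\Omega$ be its field of fractions. We view the
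support of an element of $R$ as a subset of $\Gamma_\R:=\Gamma\otimes\R$, written
additively, and $\lambda_v$ as a linear form on $\Gamma_\R$. For a non-empty
compact set $\Pi\subset\Gamma_\R$, set
\[
\hh(\Pi):=\sum_vn_v\max_\Pi\lambda_v\,.
\]
This number is invariant under translation. By Dirichlet's $S$-unit theorem,
$|x|:=\hh(\{0,x\})$ is a norm on $\Gamma_\R$ in the usual sense. We write
$\mathbb B(t)$ for its closed ball of radius $t$. Clearly,
\begin{equation}\label{eq:diam}
\hh(\Pi)\geq|x-x'|\qquad\text{for all }x,x'\in\Pi\,.
\end{equation}

\subsection{From vector spaces to modules}
The next result extends Lemma~\ref{lem:schmidt} from $\LL$ to $R$.

\begin{prop}\label{prop:module}
Let $M\subset\cO$ be a finitely generated $R$-module of rank $n\geq1$. There is a
non-zero alternating $n$-linear form $\Delta$ on the $\F$-vector space $\F M$, with
$\Delta(M^n)\subset R$, such that
\[
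\sum_vn_v\lambda_v\big(\Delta(b_{v,1},\ldots,b_{v,n})\big)\leq
\sum_vn_v\sum_{j=1}^n\lambda_v(b_{v,j})
\]
for all bases $(b_{v,1},\ldots,b_{v,n})$ of $\F M$, $v\in S$.
\end{prop}

\begin{proof}
Choose a surjection $\pi:R^p\to M$, with kernel $J$, and extend it to $\F^p$. Let
$y_1,\ldots,y_{p-n}$ be a basis of $\F J$, and set
$J_j:=J\cap(\F y_1+\cdots+\F y_j)$. We scale each $y_j$ so that the
$y_j$-coordinates of the elements of $J_j$ lie in $R$ and have no common factor.
Define
\[
\Delta(\pi x_1,\ldots,\pi x_n):=\det(y_1,\ldots,y_{p-n},x_1,\ldots,x_n)\,.
\]
Let $\varpi$ be a prime element of $R$. We may replace each $y_j$ in this
determinant by an element of $J_j\subset R^p$ whose $y_j$-coordinate is prime to
$\varpi$. This shows that $\varpi$ does not divide the denominator of any element
of $\Delta(M^n)$. Hence $\Delta(M^n)\subset R$.

Lift each $b_{v,j}$ to a vector $\tilde b_{v,j}\in\F^p$. Let $\|\cdot\|_v$ be the
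norm on $\F^p$ for which the $y_j$ and the $\tilde b_{v,j}$ form an orthogonal
basis, with $\|y_j\|_v=0$ and $\|\tilde b_{v,j}\|_v=\lambda_v(b_{v,j})$. Then
$\lambda_v(\pi x)\leq\|x\|_v$ for all $x$.

Let $B$ be a large cube in the lattice $\Gamma$, let $\LL[B]$ be its $\LL$-span,
and set $V:=\LL[B]^p$. Filter $V$ by the subspaces $V\cap J_j$. Each graded piece
embeds in $\cO$, by the $y_j$-coordinate or, for the last one, by $\pi$. Under this
embedding, the quotient norm is at least $\lambda_v$. By Lemma~\ref{lem:schmidt},
\begin{equation}\label{eq:degV}
\sum_vn_v\deg(V,\|\cdot\|_v)\geq0\,.
\end{equation}

We now bound each term from above. Fix $v$, and let $(e_j)$ be the canonical basis
of $\F^p$. There is an orthogonal basis $(x_j)$ with
$x_j\in e_j+\F e_1+\cdots+\F e_{j-1}$. By Hadamard's inequality,
\[
\sum_{j=1}^p\|x_j\|_v=\sum_{j=1}^n\lambda_v(b_{v,j})
-\lambda_v\big(\Delta(b_{v,1},\ldots,b_{v,n})\big)=:d_v\,.
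\]
Filter $V$ by the subspaces $V\cap(\F e_1+\cdots+\F e_j)$. The $j$th graded piece
is $\LL[B]$, and the quotient norm of $s\in\LL[B]$ is at most
$\lambda_v(s)+\|e_j\|_v$. It is at most $\lambda_v(s)+\|x_j\|_v$ if $sx_j\in V$.
The latter condition holds on a subspace of codimension $o(|B|)$: take the products
of a denominator of $x_j$ by the elements supported in a slightly smaller cube.
Using a $\lambda_v$-orthogonal basis of $\LL[B]$ adapted to this subspace, we
obtain
\[
\deg(V,\|\cdot\|_v)\leq p\sum_{\gamma\in B}\lambda_v(\gamma)+|B|\,d_v+o(|B|)\,.
\]
Insert this in \eqref{eq:degV}. The first terms cancel by the product formula.
Letting $B$ grow, we get $\sum_vn_vd_v\geq0$.
\end{proof}

\begin{lem}\label{lem:small}
Let $u_1,\ldots,u_p\in\Omega$ and $\beta\in\Omega^\times$ satisfy
$\beta u_j\in\cO$, $\lambda_v(u_j)\leq c$ and $\lambda_v(\beta)\leq c$ for all $j$
and $v$. Assume that $u_1,\ldots,u_n$ is a basis of $\F u_1+\cdots+\F u_p$. There
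is $c'$, depending only on $c$, $n$, $\LL$ and $S$, such that the following holds.
\begin{itemize}
\item[\rm(a)] For all $v$ and all non-zero $(t_1,\ldots,t_n)\in\F^n$, we have
\[
\Big|\lambda_v\Big(\sum_lt_lu_l\Big)-\max_l\lambda_v(t_l)\Big|\leq c'\,.
\]
\item[\rm(b)] There are elements $t_0\neq0$ and $t_{j,l}$ of $R$, supported in
$\mathbb B(c')$, such that $t_0u_j=\sum_{l\leq n}t_{j,l}u_l$ for all $j$.
\end{itemize}
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:module} to $M=\sum_jR\beta u_j$, and set
$t_0:=\Delta(\beta u_1,\ldots,\beta u_n)$. This is a non-zero element of $R$, so
$\sum_vn_v\lambda_v(t_0)\geq0$.

(a) Let $x=\sum t_lu_l$, with $t_1\neq0$, say. Use the basis
$(\beta x,\beta u_2,\ldots,\beta u_n)$ at $v$ and the basis $(\beta u_l)$
elsewhere. We get $\lambda_v(t_1)\leq\lambda_v(x)+c'$. The other inequality is
clear.

(b) Let $\Sigma$ be the union of the supports of the values of $\Delta$ on
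$n$-tuples of generators $\beta u_j$. At each $v$, use a tuple at which
$\lambda_v\circ\Delta$ is largest. We get $\hh(\Sigma)\leq c'$. Cramer's rule gives
relations of the required form with coefficients supported in $\Sigma$. It remains
to divide them by an element of $\Sigma$ and to use \eqref{eq:diam}.
\end{proof}

\section{Sequences attached to a Mahler system}\label{sec:orbits}

\subsection{Preliminary reductions}
Consider a system \eqref{eq:system} and a non-zero polynomial $b\in\Qb[z]$ such
that $bA$ has polynomial entries. We impose two conditions on the algebraic number
$\alpha$, $0<|\alpha|<1$.
\begin{itemize}
\item[(P1)] The vector $\g$ is holomorphic on the disk $|z|\leq|\alpha|$, and $b$
and $\det A$ have no zero with $0<|z|\leq|\alpha|$.
\item[(P2)] A polynomial over $\Qb$ that vanishes at $(\alpha_k,A_k(\alpha))$ for
infinitely many $k$ vanishes there for all large $k$.
\end{itemize}
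The first holds for all small $\alpha$. The next two lemmas reduce our problem to
this situation, uniformly in $\alpha$.

\begin{lem}\label{lem:singular}
Let $f_1,\ldots,f_r$ be $M_q$-functions. There is a system \eqref{eq:system} with
the following property. If the $f_i$ are well-defined at $\alpha\in\Qb$,
$0<|\alpha|<1$, and $k$ is large, then each $f_i(\alpha)$ is a $\Qb$-linear
combination of the coordinates of $\g(\alpha_k)$.
\end{lem}

\begin{proof}
Take a system $\f(z)=F(z)\f(z^q)$ in which the $f_i$ occur, and let $s$ be the
degree of a common denominator of the entries of $F$. The vectors
$(z\frac{d}{dz})^j\f$, $0\leq j\leq s$, together form a solution $\g$ of a block
triangular Mahler system, with diagonal blocks $q^jF$. The points $\alpha_j$ are
distinct and non-zero, so $F_k$ has a pole of order at most $s$ at $\alpha$. Now
compare the constant terms of the Laurent expansions at $\alpha$ in the identity
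$\f(z)=F_k(z)\f(z^{q^k})$.
\end{proof}

For (P2), we use a case of the dynamical Mordell--Lang conjecture proved by Ghioca
and Xie \cite{GX20}. Let $\Psi(z,y)=(\psi(z),L(z)y)$ be a rational self-map of
$\mathbb P^1\times\mathbb A^n$ over $\Qb$, where $\deg\psi\geq2$ and $L$ is a
matrix of rational functions. Let $x$ be a point whose orbit is well-defined. Then
the set of $k$ such that $\Psi^k(x)$ lies in a given subvariety is the union of a
finite set and finitely many arithmetic progressions.

\begin{lem}\label{lem:generic}
There is an integer $\ell\geq1$, depending only on the system, such that every
$\alpha$ satisfying {\rm(P1)} satisfies {\rm(P1)} and {\rm(P2)} for the iterated
system $\g(z)=A_\ell(z)\g(z^{q^\ell})$.
\end{lem}

\begin{proof}
Condition (P1) is preserved, with $b$ replaced by
$b_\ell(z):=\prod_{j<\ell}b(z^{q^j})$. The points $x_k=(\alpha_k,A_k(\alpha))$ form
an orbit of the rational self-map $\Psi(z,Y)=(z^q,YA(z))$ of
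$\mathbb G_m\times\mathrm{GL}_m$. The Zariski closure $Z_\alpha$ of
$\{x_k:k\geq k_0\}$ does not depend on $k_0$ when $k_0$ is large. Each of its
irreducible components contains infinitely many $x_k$, and hence dominates
$\mathbb G_m$. The map $\Psi$ sends $Z_\alpha$ dominantly to itself, so it permutes
the components.

The number $\ell_0$ of components does not depend on $\alpha$. Indeed, let
$\alpha'$ also satisfy (P1). For large $k$, the fiber of $Z_{\alpha'}$ over
$\alpha_k$ is not empty. So $x_k\in MZ_{\alpha'}$ for some
$M\in\mathrm{GL}_m(\Qb)$, acting on $Y$ from the left. This action commutes with
$\Psi$, whence $Z_\alpha\subset MZ_{\alpha'}$. By symmetry,
$Z_\alpha\subset MZ_{\alpha'}\subset MM'Z_\alpha$ for some $M'$. By Noetherianity,
these inclusions are equalities.

Set $\ell:=\ell_0!$. For large $k$, the points $x_{k\ell}$ lie in one component
$Z$. Suppose that a polynomial vanishes at infinitely many of them. By \cite{GX20},
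it vanishes at the points $x_{k_1+j\ell'}$, $j\geq0$, for some positive multiples
$k_1$ and $\ell'$ of $\ell$, with $k_1$ large. Let $Z'\subset Z$ be the closure of
these points. The union of the $\Psi^i(Z')$, $0\leq i<\ell'$, is dense in
$Z_\alpha$. Hence $\dim Z'=\dim Z$, so $Z'=Z$, and the polynomial vanishes on $Z$.
\end{proof}

\subsection{The ring $\cB$}\label{sec:ringB}
From here to the end of Section~\ref{sec:mult}, we assume (P1) and (P2), and we set
$\rho:=\log(1/|\alpha|)$. Let $\LL\subset\mathbb C$ be a Galois number field
containing $\K$, $\alpha$ and the coefficients of $\g$, $A$ and $b$. Let $v_0$ be
the place given by the inclusion in $\mathbb C$. We choose $S$ stable under
$\mathrm{Gal}(\LL/\mathbb Q)$ and so large that $\alpha$ is an $S$-unit and that
$b$ and $bA$ have $S$-integral coefficients.

We work with complex sequences indexed by $k$, and identify two of them if they
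agree for large $k$. Set
\[
\zeta:=(\alpha_k)_k\,,\qquad W:=(A_k(\alpha))_k\,,\qquad
\beta:=\big(N_{\LL/\mathbb Q}(b_k(\alpha))\big)_k\,.
\]
For $\sigma\in\mathrm{Gal}(\LL/\mathbb Q)$, the terms of $\beta$ and of
$\beta\sigma(W)$ are $S$-integral. The $k$th terms of $\beta$ and $\sigma(W)$ have
height $O(q^k)$.

Let $\cB$ be the $\LL$-algebra generated by $\zeta$ and the entries of $W$. By
(P2), it is a domain, and $x\mapsto(x_{k_i})_i$ embeds it in each of the fields
$\Omega$ of Section~\ref{sec:subspace}. Let $\cB_D$ be the set of values of the
polynomials of degree at most $D$ in $W$. Let $\cB_{D,n}$ be the set of values of
those that also have degree at most $n$ in $\zeta$. Then $\cB_D$ is a free
$\LL[\zeta]$-module, whose rank $u(D)$ satisfies \eqref{eq:hilbert}. In a fixed
basis of $\cB_D$, the least $n$ with $x\in\cB_{D,n}$ differs by a bounded amount
from the largest degree of the coordinates of $x$. Hence
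\begin{equation}\label{eq:dimB}
\dim_\LL\cB_{D,n}=u(D)\,n+O_D(1)\,.
\end{equation}

Let $E_d\subset\mathbb C$ be the $\LL$-span of the monomials of degree at most $d$
in $\g(\alpha)$. For a subspace $V\subset E_d$, let $\cB_{D,n}V$ be the space of
sequences spanned by the products of an element of $\cB_{D,n}$ and an element of
$V$. We define $\cB_DV$ in the same way. Since the elements of $\cB$ take their
values in $\LL$, we have $\cB_{D,n}V\simeq\cB_{D,n}\otimes_\LL V$.

\begin{lem}\label{lem:order}
Let $D,d\geq0$. There are a number $c$ and an injective map
$\phi:\cB_DE_d\to\LL[[z]]^{u(D+d)}$, linear over $\LL[\zeta]\simeq\LL[z]$, such that
the following holds for every $n$ and every non-zero $x\in\cB_{D,n}E_d$.
\begin{itemize}
\item[\rm(a)] Each coordinate of $\phi(x)$ has the form $Q(z,\g(z))$, with
$\deg_zQ\leq n+c$ and $\deg_{\X}Q\leq d$.
\item[\rm(b)] For every $e$, there is $x'\in\cB_{D+d}$ with
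$|x_k-x'_k|\leq|\alpha_k|^e$ for all large $k$.
\item[\rm(c)] For all large $k$, we have
$|\alpha_k|^{\val\phi(x)+c}\leq|x_k|\leq|\alpha_k|^{\val\phi(x)-c}$.
\end{itemize}
Here $\val\phi(x)$ is the least valuation of a coordinate of $\phi(x)$.
\end{lem}

\begin{proof}
Fix a basis of $E_d$ made of monomials in $\g(\alpha)$, and a basis $(u_l)$ of
$\cB_{D+d}$ over $\LL[\zeta]$. Write $x$ in the first basis, substitute
$\g(\alpha)=A_k(\alpha)\g(\alpha_k)$, and expand in the second basis. This gives
series $\phi_l$ as in (a), depending linearly on $x$, such that
\[
x_k=\sum_l\phi_l(\alpha_k)\,u_{l,k}\qquad\text{for large }k\,.
\]
Set $\phi(x):=(\phi_l)_l$. This identity shows that $\phi$ is injective. Since
$\log|u_{l,k}|\leq O(q^k)$, it also gives the upper bound in (c), and it gives (b)
by truncation of the $\phi_l$.

Set $e:=\val\phi(x)$, and suppose that $|x_k|<|\alpha_k|^{e+c}$ along a sequence
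$k_i\to\infty$. Form $\Omega$ with this sequence, and take $G=\alpha^{\mathbb Z}$.
A truncation $x'$ of high order satisfies $\lambda_{v_0}(x')\leq-(e+c)\rho$. But
Lemma~\ref{lem:small}(a), applied to the $u_l$ and $\beta^{D+d}$, gives
$\lambda_{v_0}(x')\geq-e\rho-c'$, where $c'$ depends neither on $x$ nor on $(k_i)$.
This is a contradiction if $c>c'/\rho$.
\end{proof}

Fix a non-principal ultrafilter on the indices $k$, and let $\nu(x)$ be the limit
of $\log|x_k|/\log|\alpha_k|$ along it. By Lemma~\ref{lem:order}, $\nu$ is a
valuation on the ring $\bigcup_{D,d}\cB_DE_d$, with $\nu(\zeta)=1$. On
$\cB_DE_d\setminus\{0\}$, it differs from $\val\phi$ by a bounded amount, and so it
is bounded below. The case $d=0$ gives
\begin{equation}\label{eq:nuB}
-O_D(1)\leq\nu(x)\leq n+O_D(1)\qquad(0\neq x\in\cB_{D,n})\,.
\end{equation}

We say that a subspace $V\subset E_d$ \emph{has multiplicity at most $\mu$} if, for
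every $D$,
\[
\nu(x)\leq\mu n+O_D(1)\qquad(n\geq0,\ 0\neq x\in\cB_{D,n}V)\,.
\]

\section{From multiplicity estimates to linear independence measures}
\label{sec:transfer}

This section is the core of the paper. For $a\in\cO_\K^N$, we let $H(a)$ denote the
largest modulus of the conjugates of its coordinates.

\begin{prop}\label{prop:transfer}
Let $\eta=(\eta_1,\ldots,\eta_N)$, with $\eta_1=1$, be an $\LL$-basis of a subspace
of $E_d$ of multiplicity at most $\mu$, where $\mu\geq1$. Let
$\kappa>\max\{\delta N,\theta^*\mu\}$. Then only finitely many non-zero
$a\in\cO_\K^N$ satisfy $|a\cdot\eta|\leq H(a)^{1-\kappa}$.
\end{prop}

\subsection{Strategy of proof}
Given a solution $a$, we choose $k$ so that $q^k$ is a small fixed proportion of
$\log H(a)$. To the precision that matters, the $\eta_j$ are then polynomials in
the $S$-unit $\alpha_k$, with coefficients of small height. If the coordinates of
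$a$ satisfied no linear relation with coefficients of this kind, the Subspace
Theorem would give $\kappa\leq\delta N$.

In general, some relations come close to $\eta$. We measure this by a number $\cc$,
and we measure the size of the relations by a polytope $\Pi$.
Proposition~\ref{prop:module} gives an inequality in which $\cc$ is a loss and
$\hh(\Pi)$ is a gain (Lemma~\ref{lem:first}). Pad\'e approximants show that a large
loss forces a large polytope (Lemmas~\ref{lem:deep} and~\ref{lem:second}). The two
estimates bound $\kappa$ by a convex combination of $\delta N$ and $\theta^*\mu$.

Throughout, we fix $\eps$ with $0<(N+2)\mu\eps<1$.

\subsection{Pad\'e approximants}

\begin{lem}\label{lem:pade}
There are $D_0$ and $c$ such that, for every integer $e\geq1$, one can find vectors
$y_1,\ldots,y_N\in(\cB_{D_0,e'})^N$ with non-zero determinant, where
\[
e'\leq(1+\eps-1/\mu)e+c\qquad\text{and}\qquad
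\nu(y_{i,j}-y_{i,1}\eta_j)\geq e-c\quad\text{for all }i,j\,.
\]
\end{lem}

\begin{proof}
By \eqref{eq:hilbert}, we can choose $D$ with $u(D+d)\leq(1+\eps)u$, where
$u:=u(D)$. Identify $\cB_D^N$ with $\LL[\zeta]^{Nu}$. The vectors $Q$ with
$\val\phi(Q\cdot\eta)\geq e$ form a submodule of codimension at most $(1+\eps)ue$
over $\LL$. A reduced basis of this submodule has degrees
$m_1\leq\cdots\leq m_{Nu}$, whose sum is this codimension.

A subspace of dimension $i$ over the field of fractions of $\cB$ projects
injectively to some $i$ coordinates. It therefore meets $\cB_D^N$ in a module of
rank at most $iu$. So we can pick vectors $Q_1,\ldots,Q_N$ in the reduced basis,
independent over $\cB$, such that the degree $d_i$ of $Q_i$ is at most
$m_{(i-1)u+1}$. Then $\sum d_i\leq(1+\eps)e$. Since $Q_i\cdot\eta\neq0$, the
multiplicity assumption gives $d_i\geq e/\mu-O(1)$.

Let $Q$ be the matrix with rows $Q_i$, and let the $y_i$ be the columns of its
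adjugate. Set $D_0:=ND$. The degree of $y_i$ in $\zeta$ is at most
$\sum_{j\neq i}d_j+O(1)$, which gives the bound on $e'$. For $j\geq2$, the element
$y_{i,j}-y_{i,1}\eta_j$ is the $(i,j)$ cofactor of the matrix obtained from $Q$ by
replacing its first column by $Q\eta$. This cofactor involves the column $Q\eta$,
so its valuation is at least $e-O(1)$.
\end{proof}

\subsection{The polytope attached to a sequence of solutions}
Suppose that Proposition~\ref{prop:transfer} is false. Take solutions $a_i$ with
$H(a_i)\to\infty$. Set $p:=m^2[\LL:\mathbb Q]$, and fix integers
$D^{(0)}<D^{(1)}<\cdots<D^{(\lceil\kappa/\eps\rceil)}$ with
\begin{equation}\label{eq:Dj}
D^{(0)}>D_0+d\,,\qquad\big(1-D^{(j)}/D^{(j+1)}\big)^p\geq1-\eps\,.
\end{equation}
Let $T_0$ be a large real number, and let $k_i$ be the largest integer with
$T_0q^{k_i}\leq\log H(a_i)$. Form $\Omega$ with this sequence, and set
\[
a:=(a_i)_i\in\cO^N\,,\qquad T:=\lim_\cU q^{-k_i}\log H(a_i)\in[T_0,qT_0]\,.
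\]
\emph{In the rest of this section, implied constants may depend on $\eps$, but not
on $T_0$.}

We take for $G$ a complement of the roots of unity in the group of all $S$-units. A
sequence of roots of unity of $\LL$ is constant in $\Omega$. Hence
$\zeta\in\LL^\times\Gamma$, and $R$ is stable under the termwise action of
$\mathrm{Gal}(\LL/\mathbb Q)$ on $\Omega$.

Let $S_0$ be the set of places of $\LL$ that agree with $v_0$ on $\K$. Then
$\sum_{v\in S_0}n_v=1/\delta$. For $v\in S_0$, choose
$\sigma_v\in\mathrm{Gal}(\LL/\K)$ with $\lambda_v\circ\sigma_v=\lambda_{v_0}$,
taking the identity for $v_0$. Let $z_v\in\Gamma_\R$ be the point supporting
$\sigma_v\zeta$. We have
\[
\sigma_va=a\,,\qquad\lambda_v(z_v)=-\rho\,,\qquad|z_v|=h(\alpha)\,.
\]
We write $\lambda:=\lambda_{v_0}$. For a vector, $\lambda_v$ denotes the maximum
over the coordinates.

By Lemma~\ref{lem:order}(b), there is $\tilde\eta\in\cB_d^N$, with first coordinate
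$1$, whose $k$th term is within $\exp(-\kappa Tq^k)$ of $\eta$ for large $k$. Then
\begin{equation}\label{eq:smalla}
\lambda(\tilde\eta)=0\,,\qquad\lambda(a\cdot\tilde\eta)\leq(1-\kappa)T\,.
\end{equation}
Moreover, $\lambda_v(a)\leq T$ if $v$ is Archimedean, and $\lambda_v(a)\leq0$
otherwise.

By a \emph{monomial}, we now mean a monomial in the $p$ entries of the conjugates
of $W$. Let $\cA_D\subset\Omega$ be the $\F$-span of the monomials of degree at
most $D$, and set $J_D:=\{x\in\cA_D^N:a\cdot x=0\}$. Both spaces are stable under
the $\sigma_v$. For $D\geq d$, define
\[
\cc(D):=\min\Big\{\kappa T,\ \sup_{0\neq s\in\cA_{D-d},\ y\in J_D}
\big(\lambda(s)-\lambda(s\tilde\eta-y)\big)\Big\}\,.
\]
This is a non-decreasing function with values in $[0,\kappa T]$. So there are two
consecutive terms $D'<D$ of the sequence $(D^{(j)})$ such that
\begin{equation}\label{eq:gap}
\cc(D)\leq\cc(D')+\eps T\,.
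\end{equation}
We fix them. They lie in a finite set independent of $T_0$. Set
$U:=\dim_\F\cA_D$ and $n:=\dim_\F\cA_D^N/J_D$. Since $a\neq0$, and by
\eqref{eq:hilbert} and \eqref{eq:Dj}, we have
\begin{equation}\label{eq:folner}
U\leq n\leq NU\,,\qquad\dim_\F\cA_{D-D'}\geq(1-\eps)U\,.
\end{equation}

A vector of $\cA_D^N$ is \emph{standard} if one of its coordinates is a monomial of
degree at most $D$ and the others are zero. Fix a basis of $\cA_D$ made of
monomials. Let $\|\cdot\|_v$ be the norm on $\cA_D^N$ for which the corresponding
standard vectors are orthogonal and have norm $0$. By Lemma~\ref{lem:small}(a),
\[
\|x\|_v=\lambda_v(x)+O(1)\qquad(0\neq x\in\cA_D^N)\,.
\]

Apply Proposition~\ref{prop:module} to the $R$-module generated by the elements
$\beta^Da\cdot x$, where $x$ is standard. Pull the resulting form back by
$x\mapsto\beta^Da\cdot x$. We obtain an alternating $n$-linear form $\Delta$ on
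$\cA_D^N$, which factors through $\cA_D^N/J_D$ and takes values in $R$ on tuples of
standard vectors. For all tuples $(x_{v,j})_j$ that are bases modulo $J_D$, it
satisfies
\begin{equation}\label{eq:main}
\sum_vn_v\Big(\sum_j\lambda_v(a\cdot x_{v,j})
-\lambda_v\big(\Delta(x_{v,1},\ldots,x_{v,n})\big)\Big)\geq-O(1)\,.
\end{equation}
Let $\Sigma$ be the union of the supports of the values of $\Delta$ on tuples of
standard vectors. Set
\[
\Pi:=\conv\Sigma\,,\qquad h_v:=\max_\Pi\lambda_v\,,\qquad
\hh:=\hh(\Pi)=\sum_vn_vh_v\geq0\,.
\]
By multilinearity,
\begin{equation}\label{eq:opnorm}
\lambda_v\big(\Delta(x_1,\ldots,x_n)\big)\leq h_v+\sum_j\|x_j\|_v\,.
\end{equation}

\subsection{An upper bound for $\hh$}

\begin{lem}\label{lem:first}
We have $\hh+\delta^{-1}(1-\eps)U\big(\kappa T-\cc(D)\big)\leq nT+O(1)$.
\end{lem}

\begin{proof}
For each $v$, there is a tuple of standard vectors at which $\lambda_v\circ\Delta$
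equals $h_v$. For this tuple, the expression in large parentheses in
\eqref{eq:main} is at most $nT-h_v+O(1)$ if $v$ is Archimedean, and at most
$-h_v+O(1)$ otherwise. This proves the lemma if $\cc(D)=\kappa T$.

Assume that $\cc(D)<\kappa T$. We choose a better tuple at $v_0$. Let $\|\cdot\|'$
be the quotient norm of $\|\cdot\|_{v_0}$ on $\cA_D^N/J_D$. For every $x$,
\[
\lambda(a\cdot x)\leq T+\|x\|'+O(1)\,.
\]
If $x=s\tilde\eta$ with $s\in\cA_{D-d}$, then $\|x\|'\geq\lambda(s)-\cc(D)-O(1)$.
Thus $\cA_{D-d}\tilde\eta$ embeds in the quotient. By \eqref{eq:smalla}, its
elements satisfy
\[
\lambda(a\cdot x)\leq T+\|x\|'-\big(\kappa T-\cc(D)\big)+O(1)\,.
\]
This subspace has dimension at least $(1-\eps)U$. Let $(x_j)$ be an orthogonal
basis of the quotient adapted to it. Comparing with a standard tuple by Hadamard's
inequality, we get
$\lambda(\Delta(x_1,\ldots,x_n))\geq h_{v_0}+\sum\|x_j\|'-O(1)$. So, for this tuple,
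the expression in \eqref{eq:main} at $v_0$ is at most
\[
nT-h_{v_0}-(1-\eps)U\big(\kappa T-\cc(D)\big)+O(1)\,.
\]
The same argument applies at every $v\in S_0$, with $\sigma_v\tilde\eta$ in place
of $\tilde\eta$. The lemma follows from \eqref{eq:main}.
\end{proof}

\subsection{A lower bound for $\hh$}
Call $h_v-\lambda_v(x)$ the \emph{$v$-depth} of a point $x\in\Gamma_\R$, and set
\[
\Lambda:=n\,\cc(D')\big(1/\mu-(N+2)\eps\big)\geq0\,.
\]
The next lemma says that, up to a bounded error, every line of direction $z_v$ that
meets $\Pi$ contains a point of $\Pi$ of $v$-depth at least $\Lambda$.

\begin{lem}\label{lem:deep}
For each $v\in S_0$, there is a set $\Sigma_v\subset\Sigma$ of points of $v$-depth
at least $\Lambda-O(1)$ such that
$\Pi\subset\conv\Sigma_v+\R z_v+\mathbb B(c)$, where $c=O(1)$.
\end{lem}

\begin{proof}
We treat $v=v_0$. For the other places, apply $\sigma_v$ to $\zeta$, to
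$\tilde\eta$, and to the elements $s_0$ and $y_i$ below.

Set $e:=\lfloor\cc(D')/\rho\rfloor-1$. If $e\leq0$, we may take $\Sigma_v=\Sigma$.
Otherwise, choose a non-zero $s_0\in\cA_{D'-d}$ and $y_0\in J_{D'}$ with
\begin{equation}\label{eq:contact}
\lambda(s_0\tilde\eta-y_0)\leq\lambda(s_0)-e\rho\,.
\end{equation}
Let $y_1,\ldots,y_N$ be given by Lemma~\ref{lem:pade}. Since $e\rho\leq\kappa T$,
Lemma~\ref{lem:order}(c) gives
\begin{equation}\label{eq:yi}
\lambda(y_i)\leq O(1)\,,\qquad
\lambda(y_i-y_{i,1}\tilde\eta)\leq-e\rho+O(1)\qquad(1\leq i\leq N)\,.
\end{equation}
Let $(u_l)$ be a basis of $\cA_{D-D'}$ made of monomials of degree at most $D-D'$.
The vectors $u_ly_i$, $1\leq i\leq N$, lie in $\cA_{D-d}^N$ and are independent over
$\F$. We call them \emph{special}. By \eqref{eq:folner}, we can complete them to a
basis $\mathcal X$ of $\cA_D^N$ by adding at most $\eps NU$ standard vectors.

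\medskip
\emph{Step 1: $\Delta$ is small on $\mathcal X$.} Let $x_1,\ldots,x_n$ be distinct
elements of $\mathcal X$. Let $n'\geq n-\eps NU$ be the number of special ones. We
claim that
\begin{equation}\label{eq:Deltasmall}
\lambda\big(\Delta(x_1,\ldots,x_n)\big)\leq h_v-(n'-\eps U)e\rho+O(1)\,.
\end{equation}
Consider the subspaces
$Y_1:=\cA_{D-D'}s_0\tilde\eta\subset Y_2:=\cA_{D-d}\tilde\eta$ of $\cA_D^N$. We have
$\dim Y_2/Y_1\leq\eps U$. Decompose the special $x_j$ on an orthogonal basis adapted
to $Y_1\subset Y_2$. All components have norm at most $O(1)$. By \eqref{eq:yi},
those outside $Y_2$ have norm at most $-e\rho+O(1)$. A component $ss_0\tilde\eta$
in $Y_1$ is congruent modulo $J_D$ to $s(s_0\tilde\eta-y_0)$. By
\eqref{eq:contact}, this vector also has norm at most $-e\rho+O(1)$. Now expand
$\Delta(x_1,\ldots,x_n)$. Since $\Delta$ is alternating, a non-zero term involves
at most $\eps U$ components in $Y_2\setminus Y_1$. So \eqref{eq:Deltasmall} follows
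from \eqref{eq:opnorm}.

\medskip
\emph{Step 2: definition of $\Sigma_v$.} A special vector is an $\LL$-linear
combination of standard vectors multiplied by powers $\zeta^t$, $0\leq t\leq e'$.
So each point $\gamma$ in the support of $\Delta(x_1,\ldots,x_n)$ can be written as
$\gamma'+tz_v$, with $\gamma'\in\Sigma$ and $0\leq t\leq n'e'$. By
\eqref{eq:Deltasmall}, the depth of $\gamma'$ is at least
\[
(n'-\eps U)e\rho-n'e'\rho-O(1)
\geq\big(n'(1/\mu-\eps)-\eps U\big)e\rho-O(1)\geq\Lambda-O(1)\,.
\]
Let $\Sigma_v$ be the set of all these points $\gamma'$, for all tuples in
$\mathcal X$.

\medskip
\emph{Step 3: comparison with $\Pi$.} Let $\psi$ be a linear form on $\Gamma_\R$, of
norm at most $1$, with $\psi(z_v)=0$. For $t\in R$, let $\psi(t)$ be the maximum of
$\psi$ on the support of $t$. This defines the logarithm of an ultrametric absolute
value on $\F$.

Write the elements of $\mathcal X$ and the standard vectors in our fixed basis of
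$\cA_D^N$, and multiply their coordinates by the element $t_0$ of
Lemma~\ref{lem:small}(b). We get elements of $R$ supported in
$\R z_v+\mathbb B(O(1))$. Every non-zero determinant $t$ formed with these vectors
therefore satisfies $|\psi(t)|=O(1)$. By Cramer's rule, the coordinates of a
standard vector in the basis $\mathcal X$ satisfy $\psi\leq O(1)$. By
multilinearity,
\[
\max_\Sigma\psi\leq\max_{x_j\in\mathcal X}\psi\big(\Delta(x_1,\ldots,x_n)\big)+O(1)
=\max_{\Sigma_v}\psi+O(1)\,,
\]
uniformly in $\psi$. The required inclusion follows from the separation theorem for
convex sets in $\Gamma_\R/\R z_v$.
\end{proof}

\begin{lem}\label{lem:second}
We have $(1-\eps)\Lambda\leq\theta^*\hh+O(1)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:deep} to a point $x\in\Pi$ of $v_0$-depth $0$. We find
$x'\in\Pi$, of depth at least $\Lambda-O(1)$, and $t\in\R$ such that
$|x'-x-tz_{v_0}|=O(1)$. Comparing depths gives $t\rho\geq\Lambda-O(1)$. By
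\eqref{eq:diam}, $\hh\geq t\,h(\alpha)-O(1)$. Hence
$\Lambda\leq\theta(\alpha)\hh+O(1)$.

It remains to prove the bound with $2\delta$. Set $\Pi_t:=\Pi+\mathbb B(t)$. Let $c$
be as in Lemma~\ref{lem:deep}, and choose $t>c$, $t=O(1)$, with
$(1-c/t)^{\dim\Gamma_\R}\geq1-\eps$. The set $\Pi_{t-c}$ contains a homothetic copy
of $\Pi_t$ of ratio $1-c/t$. So it fills a proportion at least $1-\eps$ of the
volume of $\Pi_t$.

For every $v\in S$, the $v$-depth is at least $-O(1)$ on $\Pi_t$. Let $v\in S_0$. By
Lemma~\ref{lem:deep}, a line of direction $z_v$ that meets $\Pi_{t-c}$ cuts $\Pi_t$
along a segment containing a point of depth at least $\Lambda-O(1)$. The depth is an
affine function, so its mean on this segment is at least $\Lambda/2-O(1)$. By
Fubini's theorem, its mean on $\Pi_t$ is at least $(1-\eps)\Lambda/2-O(1)$. But
$\sum_vn_v(h_v-\lambda_v(x))=\hh$ for every $x$. Averaging over $\Pi_t$, we obtain
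$\hh\geq(1-\eps)\Lambda/(2\delta)-O(1)$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:transfer}}
Set $x:=\hh/(nT)\geq0$ and $\chi:=(1-\eps)(1-(N+2)\mu\eps)$.
Lemmas~\ref{lem:first} and~\ref{lem:second} give $x\leq1+O(1/T)$ and
\begin{align*}
\chi\big(\kappa-\cc(D)/T\big)&\leq\delta\,(n/U)(1-x)+O(1/T)\,,\\
\chi\,\cc(D')/T&\leq\theta^*\mu\,x+O(1/T)\,.
\end{align*}
We add these inequalities, and use \eqref{eq:gap} and $n\leq NU$. This gives
\[
\chi(\kappa-\eps)\leq\max\{\delta N,\theta^*\mu\}+O(1/T)\,.
\]
Letting $T_0\to\infty$ and then $\eps\to0$, we contradict the choice of $\kappa$.
\qed

\section{A uniform multiplicity estimate}\label{sec:mult}

We keep the notation of Section~\ref{sec:ringB}. Let $\xi_1,\ldots,\xi_r\in E_1$,
and assume that $\LL$ is a field of definition of $\bxi$. Let $V_d\subset E_d$ be
the $\LL$-span of the monomials of degree at most $d$ in $\bxi$, so that
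$\dim V_d=\Phi(d)$.

\begin{prop}\label{prop:mult}
There is a number $C$, depending only on $q$ and $r$, such that $V_d$ has
multiplicity at most $C\Phi(d)$ for every $d\geq1$.
\end{prop}

We first construct elements of $\cB_{D,n}V_d$ with prescribed valuation and small
$n$. A dimension count then excludes elements whose valuation is too large.

\begin{lem}\label{lem:aux}
For each $d\geq1$, there is $D$ with the following property. For every large real
$T$, there is $x\in\cB_{D,n}V_d$ with $T/(2q)\leq\nu(x)\leq T$ and
$n\leq4T/\Phi(d)$.
\end{lem}

\begin{proof}
Choose $D$ with $u(D+d)\leq\frac32u(D)$. The inequality $\val\phi(x)\geq e$ amounts
to $u(D+d)e$ linear conditions. So, by \eqref{eq:dimB}, for large $n_0$ there is a
non-zero $x\in\cB_{D,n_0}V_d$ with $e_0:=\val\phi(x)\geq n_0\Phi(d)/2$.

For $j\geq0$, define a sequence $x^{(j)}$ by
$x^{(j)}_k:=b_j(\alpha_k)^Dx_{k+j}$. We have
$A_{k+j}(\alpha)=A_k(\alpha)A_j(\alpha_k)$, and $b_j$ and $b_jA_j$ are polynomial of
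degree $O(q^j)$. Together with Lemma~\ref{lem:order}(c), this gives
\[
x^{(j)}\in\cB_{D,\,q^j(n_0+O(1))}V_d\,,\qquad
\nu(x^{(j)})=q^j\big(e_0+O(1)\big)\,,
\]
uniformly in $j$ and $n_0$. Fix $n_0$ so large that $n_0+O(1)\leq\frac32n_0$ and
$\frac34e_0\leq e_0+O(1)\leq\frac32e_0$. Then $x^{(j)}$ has degree at most
$4\nu(x^{(j)})/\Phi(d)$ in $\zeta$, and $\nu(x^{(j+1)})\leq2q\,\nu(x^{(j)})$. Take
the largest $j$ with $\nu(x^{(j)})\leq T$.
\end{proof}

Set $B:=2^{r+1}$ and $c_1:=17qB$.

\begin{lem}\label{lem:fill}
Let $d_1$ be a power of $2$. There is $D_1$ with the following property. For every
large $T$ and every $t\in[0,T]$, there is $x\in\cB_{D_1,n}V_{c_1d_1}$ with
$t-1<\nu(x)\leq t$ and $n\leq c_1T/\Phi(d_1)$.
\end{lem}

\begin{proof}
Write $d_1=2^s$. For $0\leq i\leq s$, let $x_i$ be given by Lemma~\ref{lem:aux} with
$d_1/2^i$ and $T/B^i$ in place of $d$ and $T$. By \eqref{eq:hilbert}, its degree in
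$\zeta$ is at most $4\cdot2^{-i}T/\Phi(d_1)$. Dividing successively by
$\nu(x_0),\ldots,\nu(x_s)$, we write
\[
t=\sum_{i=0}^sm_i\,\nu(x_i)+t'\,,\qquad m_i\in\mathbb N\,,\quad m_i\leq2qB\,,
\quad0\leq t'<T/B^s\,.
\]
Since $\Phi(d_1)\leq2^{rs}(r+1)$, we have $t'\leq(r+1)T/\Phi(d_1)$. The element
$x:=\zeta^{\lfloor t'\rfloor}\prod x_i^{m_i}$ has the required valuation. Its degree
is at most $4qBd_1$ in $\bxi$ and at most $(16qB+r+1)T/\Phi(d_1)$ in $\zeta$. Its
degree in $W$ is bounded independently of $T$ and $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mult}]
Choose $c_2\geq1$ so that $c_3:=(1+1/c_2)^{r+1}$ satisfies
$(c_3-1)c_1^{r+1}\leq1/6$. Let $d_1$ be the power of $2$ in $[c_2d,2c_2d)$. Set
$d_2:=c_1d_1$, and let $D_1$ be given by Lemma~\ref{lem:fill}.

Fix $D$. Choose $D_2$ with $u(D+D_1+D_2)\leq(1+1/c_2)u(D_2)$. Let $c$ be the
constant in \eqref{eq:nuB} for $D_2$. Fix an integer $n_1>2c+1$ with
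$\dim\cB_{D_2,n_1}\geq\frac23u(D_2)n_1$.

Let $x\in\cB_{D,n}V_d$ be non-zero, and set $T:=\nu(x)/2$. We may assume that $T$ is
large. Below, implied constants do not depend on $x$ or $n$. For
$0\leq j\leq T/(2n_1)$, let $x_j$ be given by Lemma~\ref{lem:fill} with $t=2jn_1$.
Set $n_2:=\lfloor c_1T/\Phi(d_1)\rfloor+n_1$ and
\[
Y:=\sum_j\cB_{D_2,n_1}\,x_j\,,\qquad Y':=x\,\cB_{D_2,n_2}V_{d_2}\,.
\]
By \eqref{eq:nuB}, non-zero elements of different summands of $Y$ have different
valuations. So the sum is direct, $\dim Y\geq u(D_2)T/3$, and $\nu\leq T+O(1)$ on
$Y\setminus\{0\}$. On $Y'$, we have $\nu\geq2T-O(1)$. Hence $Y\cap Y'=0$.

Both spaces lie in $\cB_{D+D_1+D_2,\,n+n_2}V_{d+d_2}$. We compare dimensions and
divide by $u(D_2)$. By \eqref{eq:dimB} and \eqref{eq:hilbert}, this gives
\[
T/3+n_2\Phi(d_2)\leq c_3(n+n_2)\Phi(d_2)+O(1)\,.
\]
By \eqref{eq:hilbert} again, $n_2\Phi(d_2)\leq c_1^{r+1}T+O(1)$. Since $c_3\leq2$,
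it follows that $T/6\leq2n\Phi(d_2)+O(1)$. Therefore
\[
\nu(x)=2T\leq24(2c_1c_2)^r\,\Phi(d)\,n+O(1)\,.\qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:general} and~\ref{thm:system}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:general}}
Take the system given by Lemma~\ref{lem:singular} and the integer $\ell$ given by
Lemma~\ref{lem:generic}. Neither depends on $\alpha$. For large $k$, the point
$\alpha_k$ satisfies (P1) and (P2) for the $\ell$th iterate of the system, and
$\theta(\alpha_k)=\theta(\alpha)$. We apply the previous sections to this iterate
and this point, with $\LL$ so large that $\xi_1,\ldots,\xi_r\in E_1$. By
Proposition~\ref{prop:mult}, $V_d$ has multiplicity at most $C\Phi(d)$, where $C$
depends only on $q^\ell$ and $r$.

Let $\eta$ be a basis of $V_d$ made of $N=\Phi(d)$ monomials in $\bxi$, with
$\eta_1=1$. Since $\K$ is a field of definition, every monomial of degree at most
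$d$ in $\bxi$ is a $\K$-linear combination of the $\eta_j$. So there is an integer
$t\geq1$ with the following property. For every $P\in\cO_\K[\X]$ of degree at most
$d$, we have $tP(\bxi)=a\cdot\eta$ for some $a\in\cO_\K^N$ with $H(a)=O(H(P))$.
Proposition~\ref{prop:transfer} now gives the upper bound. The last assertion
follows from \eqref{eq:dirichlet}.
\qed

\subsection{Proof of Theorem~\ref{thm:system}}
Write the system as \eqref{eq:system}, with $\g=(f_1,\ldots,f_r)$. Then
$\bxi=A_k(\alpha)\g(\alpha_k)$ for all $k$. We argue as above with this system. By
Lemma~\ref{lem:order}(a) and (c), the space $E_d$ has multiplicity at most $\mu$ for
every $\mu>\mu_d$. Note that $\mu_d\geq1$. Proposition~\ref{prop:transfer} gives the
upper bound.

Assume now that $\K$ contains $\alpha$ and the coefficients of $\g$ and $A$. Then
$\bxi\in\K_\infty^r$. Also $h(\alpha)\geq\delta^{-1}\log(1/|\alpha|)$, so that
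$\theta^*=\theta(\alpha)$. In view of \eqref{eq:dirichlet}, it remains to show that
$\omega+1\geq\theta(\alpha)\mu_d$ whenever \eqref{eq:alt} holds.

Let $Q\in\cO_\K[z,\X]$ have degree at most $n$ in $z$ and at most $d$ in $\X$, and
assume that $e:=\val Q(z,\g(z))$ is finite. Set
$P_k(\X):=Q(\alpha_k,A_k(\alpha)^{-1}\X)$. Then $|P_k(\bxi)|\asymp|\alpha_k|^e$ for
large $k$. At a place $v$ of $\K$, the coefficients of $P_k$ are bounded by
\[
B_v:=c_v\max\{1,|\alpha_k|_v\}^n\max\{1,|A_k(\alpha)^{-1}|_v\}^d\,,
\]
where $c_v\geq1$ does not depend on $k$, and $c_v=1$ if $v$ is finite. Set
$H_k:=c_\K\prod_vB_v^{n_v}$, the product running over all places of $\K$. For a
suitable constant $c_\K$, Minkowski's theorem gives $t\in\K^\times$ with
$|t|_vB_v\leq1$ at the finite places and $|t|_vB_v\leq H_k$ at the others. So $tP_k$
has integral coefficients and height at most $H_k$, and $|t|\leq H_k$. By
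\eqref{eq:alt},
\[
H_k^{-\omega}\ll H_k|\alpha_k|^e\,.
\]
For large $k$, we have $\log H_k\leq(n\,h(\alpha)+c)q^k$, where $c$ does not depend
on $Q$. Letting $k\to\infty$, we get
\[
e\log(1/|\alpha|)\leq(\omega+1)\big(n\,h(\alpha)+c\big)\,.
\]
This bound extends to all $Q\in\Qb[z,\X]$. Indeed, if we decompose $Q$ on a basis of
$\Qb$ over $\K$, then $e$ is the least of the valuations given by the components.
Hence $\theta(\alpha)\mu_d\leq\omega+1$.
\qed

\subsection{Examples}\label{sec:examples}
Let $f\in\Qb[[z]]$ be a transcendental solution of
$f(z)=r_1(z)f(z^q)+r_0(z)$, where $r_0,r_1\in\Qb(z)$. We apply
Theorem~\ref{thm:system} to the pair $(1,f)$, at a regular point $\alpha$. By
Mahler's theorem, $f(\alpha)$ is transcendental. So we may take $\K=\mathbb Q$, and
$\Phi(d)=d+1$.

A classical resultant argument gives $\mu_d\leq(q+1)d$. It is enough to consider an
irreducible $Q(z,X)$, of degree $n$ in $z$ and $d'$ in $X$, with $1\leq d'\leq d$.
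Let $Q^*$ be obtained from $Q(z^q,(X-r_0)/r_1)$ by clearing denominators. If
$Q\nmid Q^*$, their resultant in $X$ is non-zero. It has degree at most
$(q+1)dn+O_d(1)$ and valuation at least $\val Q(z,f)$. If $Q\mid Q^*$, let $F$ be
the quotient of $Q(z,f)$ by the leading coefficient of $Q$ in $X$. Then
$F(z)=r_1(z)^{d'}F(z^q)$, so $\val F=O_d(1)$ and $\val Q(z,f)\leq n+O_d(1)$. This
proves the bound on $\mu_d$. We conclude that
\[
w_d(f(\alpha))+1\leq\max\big\{d+1,\ (q+1)\min\{\theta(\alpha),2\}\,d\big\}\,.
\]
In particular, if $f(\alpha)$ is real and $\theta(\alpha)\leq1/(q+1)$, then
$w_d(f(\alpha))=d$ for all $d$. For $q=2$, this covers the reduced fractions $a/b$
with $b^{2/3}\leq|a|<b$, such as $3/4$.

Next, let $f=\sum_{i\geq0}z^{q^i}$ with $q\geq3$, and set
$p_j:=\sum_{i\leq j}z^{q^i}$. The polynomials $X-p_j$ show that $\mu_1\geq q$. Let
$Q_0$ and $Q_1\neq0$ have degree at most $n$, where $n\geq q$, and let $j$ be the
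least integer with $(q-1)q^j>n$. If $Q_0+Q_1p_j\neq0$, then
$\val(Q_0+Q_1f)\leq n+q^j\leq qn$. Otherwise $n\geq\deg Q_1+q^j$, and the valuation
is at most $\deg Q_1+q^{j+1}\leq qn$. So $\mu_1=q$, and the irrationality exponent
$w_1+1$ of $f(a/b)$ equals $\max\{2,q\,\theta(a/b)\}$.

Finally, let $f=\prod_{i\geq0}(1-z^{2^i})$. Its Hankel determinants are all non-zero
\cite{APWW}, which gives $\mu_1=2$. So, for real algebraic $\alpha$ with
$0<|\alpha|<1$, the irrationality exponent of $f(\alpha)$ is at most $4$. It equals
$2$ whenever $\theta(\alpha)\leq1$, and in particular for every rational $\alpha$.

\section{State of the art}\label{sec:history}

\subsection{Algebraic independence measures}
Galochkin \cite{Ga80} showed that the transcendental values of solutions of
first-order Mahler equations are $S$-numbers. For systems of $m$ algebraically
independent functions, Becker \cite{Be91} and Nishioka \cite{Ni91} obtained an
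exponent $cd^m$ by Nesterenko's elimination method. Adamczewski and Faverjon
\cite{AF25,AF26} removed the assumptions on the functions and on the point, which
led to Theorem~\ref{thm:AF}. In these statements, $c$ depends on $\alpha$. Since
$\Phi(d)=O(d^s)$, where $s\leq\tau$ is the transcendence degree of $\bxi$,
Theorem~\ref{thm:general} recovers exponents of this shape. Its proof uses neither
elimination theory nor Nishioka's multiplicity estimate.

\subsection{Exact exponents}
The exact values that we know of in the literature concern mainly the degree $d=1$
and the points $1/b$. Bugeaud \cite{Bu11} proved that the Thue--Morse--Mahler
numbers have irrationality exponent $2$, and his method was extended in \cite{BHWY}.
For first-order equations, Badziahin \cite{Ba19} and Rajchert \cite{Ra24} expressed
the irrationality exponent of $f(1/b)$ in terms of the continued fraction of $f$.
This corresponds to the case $d=1$, $\theta=1$ of Theorem~\ref{thm:system}. See
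\cite{VW} for simultaneous approximation. These proofs evaluate Pad\'e approximants
at $\alpha$. When $\theta(\alpha)<1$, the exponents of the resulting approximations
are multiplied by $\theta(\alpha)$, and in general they no longer give a sharp
measure.

\subsection{Sources of the method}
Lemma~\ref{lem:gauss} is a form of Evertse's theorem on sums of $S$-units
\cite{Ev84}. Corvaja and Zannier used the Subspace Theorem to trace good rational
approximations of quotients of power sums back to functional ones \cite{CZ05}.
Proposition~\ref{prop:module} is in this spirit, and its proof in rank one is close
to the estimates for greatest common divisors in \cite{BCZ,Le19,GW}. Our treatment
of the matrix $W$ follows the idea behind the Subspace Theorem with moving targets
\cite{RV}. Auxiliary functions in which $A_k(\alpha)$ is treated as a variable come
from \cite{AF23}. The way we use them resembles the graded Pad\'e approximants of
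Chudnovsky for $E$-functions; see \cite{FR}. Uniform bounds for periods, as in
Lemma~\ref{lem:generic}, appear for other skew-linear maps in \cite{GX18}.

\subsection{Remaining questions}
When $\K$ does not contain $\alpha$ and the coefficients, and $\theta(\alpha)$ is not
small, we obtain only an upper bound for $\omega_d$. We also do not know whether
$\mu_d/\Phi(d)\to1$ for every Mahler system. By Theorem~\ref{thm:system}, a positive
answer would give $\omega_d+1\leq\delta\,\Phi(d)$ for all large $d$, at every regular
point with $\theta(\alpha)<\delta$.

\end{document}
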